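\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OOO}{\mathscr{O}}
\newcommand{\AAA}{\mathscr{A}}
\newcommand{\KKK}{\mathscr{K}}
\newcommand{\RRR}{\mathscr{R}}
\newcommand{\UUU}{\mathscr{U}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\lev}{\operatorname{lev}}

\renewcommand\labelenumi{\rm (\roman{enumi})}
\renewcommand\theenumi{\rm (\roman{enumi})}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{claim}[subsection]{Claim}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
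\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{notation}[subsection]{Notation}
\newtheorem{setup}[subsection]{Setup}

\title{A uniform Bertini--Noether theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F(t,x,y)$ be a polynomial over an algebraically closed field $\Bbbk$ of characteristic zero. We prove that the number of constants $c$ for which $F(c,x,y)$ is reducible over $\Bbbk(x)$, if finite, is bounded in terms of the degrees of $F$ in $t$ and $y$ alone. It follows that a curve over a function field has a uniformly bounded number of rational points at which a given non-composite function takes a constant value. For pencils our bound is optimal up to a logarithmic factor.
\end{abstract}
\maketitle

\section{Introduction}

An \textit{exceptional value} of a polynomial $F\in\Bbbk[t,x,y]$ of degree $m\ge 1$ in $y$ is a constant $c\in\Bbbk$ such that $F(c,x,y)$, regarded as an element of $\Bbbk(x)[y]$, is reducible or has degree less than $m$. Here $\Bbbk$ is algebraically closed of characteristic zero. By the Bertini--Noether theorem, either all values are exceptional or only finitely many are.

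In the latter case the work of Ruppert \cite{Rup} gives at most $a(d^2-1)$ values at which the plane curve $F(c,x,y)=0$ is reducible, where $a=\deg_tF$ and $d$ is the total degree in $x$ and $y$. Pencils, that is, the case $a=1$, have been studied since Poincar\'e; see \cite{Ste,Lor,Vis,Bod}, and see \cite{BC,Che} for bounds in terms of the Newton polygon. All these bounds grow with $\deg_xF$, which measures the height of the curve $F=0$ over the function field $\Bbbk(x)$. By analogy with the uniformity problem for rational points \cite{CHM,Cap}, one can ask for a bound that does not involve the height. Such bounds are known for equations of the form $y^m=f(t,x)$, where the question is a version of B\"uchi's problem \cite{Voj,PPV,Pas}.

We answer this question for arbitrary $F$. The results are as follows.

\subsubsection*{Exceptional values.}
If $F$ has one value that is not exceptional, then it has at most $100\,am^2$ exceptional values, whatever its degree in $x$ (Corollary~\ref{cor:poly}). The same holds if $x$ stands for several variables. No bound of this kind exists in positive characteristic (Example~\ref{ex:char}).

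\subsubsection*{Rational points.}
Let $C$ be a curve of genus $p$ over the function field of a $\Bbbk$-curve of gonality $\gamma$. Let $t$ be a function of degree $m\ge2$ on $C$ such that $\Bbbk(t)$ is algebraically closed in the function field of $C$. Then $t$ takes a constant value at no more than $200\,\gamma^2m(m+p)$ rational points (Corollary~\ref{cor:points}). The bound involves neither the Mordell--Weil rank nor the number of places of bad reduction.

\subsubsection*{Pencils.}
For a non-composite rational function in $x$ and $y$ of degree $m$ in $y$, the members of the corresponding pencil that are reducible over $\Bbbk(x)$ have at most $272\,m\lceil\log_2m\rceil$ irreducible factors in total (Theorem~\ref{thm:pencil}). There are examples with $m$ reducible members.

\medskip
Section~\ref{sec:prelim} introduces a surface with two fibrations and estimates its invariants. In Section~\ref{sec:levels} we attach to each factor of a reducible specialization a number called its level. We show that the factors of small level come from a proper subcover. In Section~\ref{sec:relations} we show that the factors of large level satisfy few relations of small degree. Relations are then constructed from logarithmic forms, in Section~\ref{sec:main} for arbitrary covers and in Section~\ref{sec:pencils}, more economically, for pencils. Two facts on products of linear subspaces are placed in Appendix~\ref{sec:app}.

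\section{Preliminaries}
\label{sec:prelim}

The ground field $\Bbbk$ is always algebraically closed and of characteristic zero.

\subsection*{Notation}
\begin{itemize}
\item $K:=\Bbbk(x)$;
\item $\OOO(k)$ is the line bundle of degree $k$ on the projective line with coordinate $x$;
\item the degree of a coherent sheaf on this line is $\chi-\rk$, so torsion is taken into account;
\item the \textit{summands} of a vector bundle on this line are the line bundles in its decomposition into a direct sum;
\item $VW$ is the linear span of the products of elements of subspaces $V$ and $W$ of a commutative algebra.
\end{itemize}

\begin{definition}
A finite field extension $L$ of $\Bbbk(x,t)$ is \textit{non-composite} if $\Bbbk(t)$ is algebraically closed in $L$.
\end{definition}

Let $L$ be such an extension and let $C$ be the regular projective curve over $K$ with function field $L$. We do not assume that $C$ is geometrically connected. Put
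\[
m:=[L:\Bbbk(x,t)],\qquad p:=\dim_KH^1(C,\OOO_C).
\]
By a \textit{fiber} of $C$ we mean the set of closed points of $C$ lying over a point of $\PP^1(\Bbbk)$ under the map $t\colon C\to\PP^1_K$. Let $\Sigma(L)$ be the union of all fibers that contain at least two points. Our aim is to bound $|\Sigma(L)|$. If $m=1$, then $\Sigma(L)$ is empty.

\begin{setup}
\label{setup}
Assume that $m\ge2$. Let $Y$ be the minimal resolution of the normalization of $\PP^1\times\PP^1$ in $L$. The functions $x$ and $t$ define morphisms
\[
\pi\colon Y\longrightarrow\PP^1,\qquad \varphi\colon Y\longrightarrow\PP^1,
\]
and no $(-1)$-curve is contracted by both. Put $D_x:=\pi^*(\infty)$ and $D_t:=\varphi^*(\infty)$. Then $D_x^2=D_t^2=0$ and $D_x\cdot D_t=m$.

The generic fiber of $\pi$ is $C$. The generic fiber of $\varphi$ is a smooth geometrically connected curve $\Gamma$ over $\Bbbk(t)$, which also has function field $L$. The closed points of $C$ (resp.\ $\Gamma$) correspond to the prime divisors of $Y$ on which $x$ (resp.\ $t$) is not constant.

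A general fiber of $\varphi$ is irreducible, so $\Sigma(L)$ is finite. After a fractional linear change of $t$ we may and do assume that $\Sigma(L)$ has no points over $t=\infty$.

Since $h^0(\Gamma,\OOO_\Gamma)=1$, on the $x$-line over $\Bbbk(t)$ we have
\begin{equation}
\label{eq:A}
\AAA:=x_*\OOO_\Gamma\simeq\bigoplus_{i=1}^m\OOO(-e_i),\qquad 0=e_1<e_2\le\dots\le e_m=:e.
\end{equation}
By duality, $x_*\omega_\Gamma\simeq\bigoplus\OOO(e_i-2)$.
\end{setup}

The number $e\ge 1$ plays the role of the height. It is not bounded in terms of $m$ and $p$.

\begin{lemma}
\label{lemma:invariants}
In the above notation the following assertions hold:
\begin{enumerate}
\item\label{inv:omega}
for any integer $n$, the summands of $\pi_*\Omega_Y^1(nD_t)$ have degree at most $\max\{0,e-2\}$;
\item\label{inv:chi}
$\chi(\OOO_Y)\le1+p(e-1)$;
\item\label{inv:K}
$-K_Y^2\le8me+8p-8$.
\end{enumerate}
\end{lemma}

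\begin{proof}
Let $\mathscr E$ be a vector bundle on $Y$. A summand $\OOO(k)$ of $\pi_*\mathscr E$ gives a non-zero section of $\mathscr E(-kD_x)$, and this section remains non-zero on $\Gamma$. The restriction of $\Omega^1_Y(nD_t)$ to $\Gamma$ is an extension of $\omega_\Gamma$ by $\OOO_\Gamma$. So \ref{inv:omega} follows from \eqref{eq:A} and its dual.

In the same way, the summands of $\pi_*\omega_Y$ have degree at most $e-2$. This bundle has rank $p$, hence $h^0(Y,\omega_Y)\le p(e-1)$. This gives \ref{inv:chi}.

For \ref{inv:K} we first show that $M:=K_Y+2D_x+2D_t$ is nef. Otherwise, by the cone theorem, $M$ is negative on a $K_Y$-negative extremal ray. Since $Y\not\simeq\PP^2$, this ray is generated by an irreducible curve $E$ with $-2\le K_Y\cdot E<0$. Then $(D_x+D_t)\cdot E=0$, and $E^2<0$ by the Hodge index theorem. Thus $E$ is a $(-1)$-curve contracted by $\pi$ and $\varphi$, which is impossible.

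By adjunction,
\[
K_Y\cdot D_x=-2\chi(\OOO_C)\le2p-2,\qquad
K_Y\cdot D_t=-2\chi(\OOO_\Gamma)=2\sum e_i-2m\le2me-2m.
\]
It remains to substitute these into $0\le M^2=K_Y^2+4K_Y\cdot(D_x+D_t)+8m$.
\end{proof}

\section{Levels}
\label{sec:levels}

We keep Setup~\ref{setup}. For a real number $h\ge0$, let $L_h\subset L$ be the $\Bbbk(x,t)$-linear span of $H^0(\Gamma,\OOO_\Gamma(\lfloor h\rfloor D_x))$. By \eqref{eq:A}, its dimension is
\[
u(h):=|\{i\mid e_i\le h\}|.
\]
Thus $L_0=\Bbbk(x,t)$, and $L_h=L$ if and only if $h\ge e$. Moreover,
\begin{equation}
\label{eq:mult}
L_hL_{h'}\subset L_{h+h'}.
\end{equation}

\begin{definition}
The \textit{level} $\lev(P)$ of a point $P\in\Sigma(L)$ is the least integer $h$ such that $L_h$ contains a function that is regular on the fiber through $P$, equals $1$ at $P$, and vanishes at the other points of this fiber.
\end{definition}

Clearly, $\lev(P)\le e$. Let $h_0$ be the least integer such that $L_{h_0}$ generates the field $L$. Then $1\le h_0\le e$.

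\begin{lemma}
\label{lemma:growth}
For any real $H\ge h_0$ we have $e\,u(H)<2mH$. In particular, $h_0>e/m$.
\end{lemma}

\begin{proof}
Put $j:=\lceil e/H\rceil-1$. If $j=0$, then $e\le H$, and the inequality follows from $u(H)\le m$. Let $j\ge1$. Since $jH<e$, the $j$th power of $L_H$ is a proper subspace of $L$ by \eqref{eq:mult}. Corollary~\ref{cor:kneser} gives $(j+1)u(H)<2m$, and we have $j+1\ge e/H$. The last assertion holds because $u(h_0)\ge2$.
\end{proof}

Additive theorems of Kneser type have been used before to constrain the numbers $e_i$ and their arithmetic analogs; see \cite{Vem}.

\begin{lemma}
\label{lemma:subcover}
Let $L'\subset L$ be the subfield generated by $L_{h_0-1}$. Then $L'$ is a non-composite extension of $\Bbbk(x,t)$ whose invariants satisfy $m'\le m/2$ and $p'\le p$. Moreover, at most $|\Sigma(L')|$ points of $\Sigma(L)$ have level less than $h_0$.
\end{lemma}

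\begin{proof}
The field $L'$ is a proper subfield of $L$ containing $\Bbbk(x,t)$. Hence it is non-composite and $m'\le m/2$. Let $C\to C'$ be the corresponding map of curves. The trace shows that $H^1(C',\OOO_{C'})$ injects into $H^1(C,\OOO_C)$, so $p'\le p$.

Suppose that $\lev(P)<h_0$. Then a function from $L'$ separates $P$ from all the other points of its fiber. Hence none of these points has the same image in $C'$ as $P$. It follows that the image of $P$ lies in $\Sigma(L')$ and determines $P$.
\end{proof}

By induction on $m$, it is therefore enough to count the points of level at least $h_0$.

\section{Relations}
\label{sec:relations}

Fix a subset $S\subset\Sigma(L)$.

\begin{definition}
\label{def:relation}
A vector $\lambda=(\lambda_P)\in K^S$ is a \textit{relation of degree at most $h$} if there is a function $\psi\in L_h$ such that the differential $\psi\,\dd t$ on the $K$-curve $C$ has the following properties:
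\begin{enumerate}
\item at each $P\in S$ it has at most a simple pole, with residue $\lambda_P\in K\subset K(P)$;
\item it is regular at all the other points of the fibers that meet $S$.
\end{enumerate}
Such vectors form a $K$-subspace $W_h\subset K^S$.
\end{definition}

We will check the condition $\psi\in L_h$ by looking at $\psi\,\dd t$ as a form on the surface $Y$. A rational $1$-form is \textit{logarithmic along} a prime divisor $E\subset Y$ if it belongs to $\Omega^1_Y(\log E)$ at the generic point of $E$. For any $f\in L^*$, the form $\dd\log f$ is logarithmic along every $E$.

\begin{lemma}
\label{lemma:log}
Let $\psi\in L$ and let $k\ge0$ be an integer. Assume that $\psi\,\dd t$ is logarithmic along every prime divisor that is not a component of $D_x$, and that $x^{-k}\psi\,\dd t$ is logarithmic along every component of $D_x$. Then $\psi\in L_k$.
\end{lemma}

\begin{proof}
Let $E\subset Y$ be a prime divisor on which $t$ is not constant, and let $s$ be its local equation. In characteristic zero the restriction of $\dd t$ to $E$ is non-zero. So $\dd\log s$ and $\dd t$ form a basis of $\Omega_Y^1(\log E)$ at the generic point of $E$. Hence $\psi$ is regular along $E$ if $E\not\subset D_x$, and $x^{-k}\psi$ is regular along $E$ otherwise. This means that $\psi\in H^0(\Gamma,\OOO_\Gamma(kD_x))$.
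\end{proof}

\begin{proposition}
\label{prop:count}
Let $h>0$ and assume that $\lev(P)>h$ for all $P\in S$. Assume also that there are at least $|S|-r$ linearly independent vectors $\lambda^{(j)}\in W_{k_j}$, where $k_j\ge0$ and $\sum k_j\le\delta$. Then
\[
|S|\le2r+4\delta/h.
\]
\end{proposition}

\begin{proof}
We claim that $\dim W_{h/2}\le|S|/2$. If not, then by Lemma~\ref{lemma:square} there is a point $P\in S$ whose coordinate vector is a sum of coordinatewise products $\sum_i\lambda_i\lambda_i'$ with $\lambda_i,\lambda_i'\in W_{h/2}$. Let $\psi_i,\psi_i'\in L_{h/2}$ be the corresponding functions and put $c:=t(P)$.

At a point $Q$ of the fiber over $c$, the differential $\dd t/(t-c)$ has a simple pole whose residue is the ramification index $\nu_Q$. Hence $(t-c)\psi_i$ is regular at $Q$. Its value there is $\lambda_{i,Q}/\nu_Q$ if $Q\in S$, and $0$ otherwise. The same applies to $\psi_i'$. Therefore the function
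\[
\nu_P^2\,(t-c)^2\sum_i\psi_i\psi_i'
\]
equals $1$ at $P$ and vanishes at the other points of the fiber. It lies in $L_h$ by \eqref{eq:mult}. This contradicts $\lev(P)>h$, and the claim follows.

Thus at least $|S|/2-r$ of the numbers $k_j$ exceed $h/2$. So $(|S|/2-r)\,h/2\le\delta$.
\end{proof}

\section{The uniform bound}
\label{sec:main}

\begin{theorem}
\label{thm:main}
For any non-composite extension $L$ of $\Bbbk(x,t)$ we have
\[
|\Sigma(L)|\le188\,m(m+p).
\]
\end{theorem}

To construct relations we adapt the argument of Darboux and Jouanolou \cite{Jou}, in which a linear dependence between classes of invariant curves produces a logarithmic form. That argument was applied to reducible fibers in \cite{Che}. There the coefficients are constants, so the number of curves needed grows with the height. Here the coefficients are polynomials in $x$, and the height affects only their degrees.

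\begin{notation}
In Setup~\ref{setup}, put $w:=m+p$ and let $n$ be the least integer such that $(n-2)m>2p-2$. Then $n\ge2$ and $nm\le3m+2p-2$. Put
\[
\RRR:=R^1\pi_*\Omega^1_Y(-nD_t),\qquad r:=2nm\le6w.
\]
The restriction of $\Omega^1_Y$ to $C$ is an extension of $\omega_C$ by $\OOO_C$, and $\deg\omega_C\le2p-2$. A line bundle of negative degree on $C$ has no sections, so
\begin{equation}
\label{eq:vanish}
\pi_*\Omega^1_Y(-nD_t)=0,\qquad\pi_*\omega_Y((2-n)D_t)=0.
\end{equation}
By Riemann--Roch on $C$, the sheaf $\RRR$ has rank $r$. It may have torsion.
\end{notation}

\begin{claim}
\label{claim:degree}
Any coherent subsheaf of $\RRR$ has degree at most $22we$.
\end{claim}

\begin{proof}
By Riemann--Roch and Noether's formula,
\[
\chi(\Omega^1_Y(D))=K_Y^2-10\chi(\OOO_Y)+D^2
\]
for any divisor $D$ on $Y$. By \eqref{eq:vanish}, $\chi(\RRR)=-\chi(\Omega^1_Y(-nD_t))$. Using Lemma~\ref{lemma:invariants} and $r\ge 2$, we obtain
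\[
\deg\RRR=10\chi(\OOO_Y)-K_Y^2-r\le10pe+8me\le10we.
\]

Since $(\Omega^1_Y)^\vee\otimes\omega_Y\simeq\Omega_Y^1$, relative duality gives $\RRR^\vee\simeq\pi_*\Omega_Y^1(nD_t)\otimes\OOO(2)$. By Lemma~\ref{lemma:invariants}\ref{inv:omega}, the summands of $\RRR^\vee$ have degree at most $\max\{2,e\}\le2e$. Hence any quotient of $\RRR$ has degree at least $-2er\ge-12we$. The claim follows by additivity of the degree.
\end{proof}

\begin{claim}
\label{claim:relations}
For any $S\subset\Sigma(L)$ there are at least $|S|-r$ linearly independent vectors $\lambda^{(j)}\in W_{k_j}$ with $\sum k_j\le22we$.
\end{claim}

\begin{proof}
For $P\in S$, let $\bar P\subset Y$ be its closure. This curve lies in a fiber of $\varphi$ and does not meet $D_t$. Choose an open cover $Y=\bigcup Y_i$ and equations $s_{P,i}$ of $\bar P$ on $Y_i$ such that $s_{P,i}=1$ whenever $Y_i$ meets $D_t$. The forms $\dd\log(s_{P,i}/s_{P,i'})$ make up a cocycle with values in $\Omega^1_Y(-nD_t)$, and so they define a global section of $\RRR$. These sections give a morphism
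\[
\tau\colon\OOO^{S}\longrightarrow\RRR.
\]
Write $\KKK:=\ker\tau\simeq\bigoplus\OOO(-k_j)$. Then $k_j\ge0$ and $\rk\KKK\ge|S|-r$. The sum $\sum k_j$ is the degree of the image of $\tau$, so it is at most $22we$ by Claim~\ref{claim:degree}.

Let $\lambda$ be a section of $\KKK$ over an affine open set $V\subset\PP^1$. The corresponding combination of the cocycles is a coboundary on $\pi^{-1}(V)$. Hence there are sections $\theta_i$ of $\Omega^1_Y(-nD_t)$ over $Y_i\cap\pi^{-1}(V)$ such that the rational form
\begin{equation}
\label{eq:eta}
\eta_\lambda:=\sum_{P\in S}\lambda_P\,\dd\log s_{P,i}-\theta_i
\end{equation}
does not depend on $i$. By the first equality in \eqref{eq:vanish}, the $\theta_i$ are unique. So $\eta_\lambda$ depends $\OOO$-linearly on $\lambda$ and does not change when $V$ is shrunk.

Consider the $2$-form $\eta_\lambda\wedge\dd t$. Near $\bar P$ we have $t-t(P)=s_{P,i}\,v$ with $v$ regular, so
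\[
\dd\log s_{P,i}\wedge\dd t=\dd s_{P,i}\wedge\dd v
\]
is regular. The form $\dd t$ is a section of $\Omega^1_Y(2D_t)$. Therefore $\eta_\lambda\wedge\dd t$ is a section of $\omega_Y((2-n)D_t)$ over $\pi^{-1}(V)$, and it vanishes by \eqref{eq:vanish}. Thus $\eta_\lambda=\psi_\lambda\,\dd t$ for some $\psi_\lambda\in L$. By \eqref{eq:eta}, this form is logarithmic along all prime divisors of $\pi^{-1}(V)$, and its residues on $C$ are as in Definition~\ref{def:relation}.

Now let $\lambda^{(j)}$ generate the summand $\OOO(-k_j)$ over $\{x\neq\infty\}$. Then $x^{-k_j}\lambda^{(j)}$ is a section of $\KKK$ over $\{x\ne0\}$. Lemma~\ref{lemma:log} shows that $\psi_{\lambda^{(j)}}\in L_{k_j}$, so $\lambda^{(j)}\in W_{k_j}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We argue by induction on $m$, the case $m=1$ being trivial. Let $S$ be the set of points of level at least $h_0$. By Lemma~\ref{lemma:growth}, their levels exceed $e/m$. Apply Proposition~\ref{prop:count} with $h=e/m$ to the relations from Claim~\ref{claim:relations}. The number $e$ cancels, and we get
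\[
|S|\le12w+88mw\le94mw.
\]
By Lemma~\ref{lemma:subcover} and the induction hypothesis, the number of remaining points of $\Sigma(L)$ is at most $188\,m'(m'+p')\le94mw$.
\end{proof}

\begin{corollary}
\label{cor:poly}
Let $F\in\Bbbk[t,x_1,\dots,x_l,y]$ have degree at most $a$ in $t$ and degree $m\ge 1$ in $y$. Assume that for some $c\in\Bbbk$ the specialization $F|_{t=c}$ is an irreducible polynomial of degree $m$ over $\Bbbk(x_1,\dots,x_l)$. Then the same is true for all but at most $100\,am^2$ values of $c$.
\end{corollary}

\begin{proof}
We may assume that $a\ge1$. Let $c_0$ be a value that is not exceptional. Restrict $F$ to a general line in the space with coordinates $x_1,\dots,x_l$. By Bertini's irreducibility theorem, $c_0$ is still not exceptional, while every exceptional value remains exceptional. So we may assume that $l=1$.

Suppose that over a finite extension of $\Bbbk(t)$ the polynomial $F$ is a product of two factors of positive degree in $y$. By Gauss's lemma we can reduce this factorization at a place over $t=c_0$. Since $F|_{t=c_0}$ has degree $m$, both factors keep their degrees in $y$. This contradicts the choice of $c_0$. Thus $L:=\Bbbk(x,t)[y]/(F)$ is a non-composite extension of degree $m$.

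The curve $C$ is the normalization of a curve of bidegree $(a',m)$ in $\PP^1_K\times\PP^1_K$, where $a'\le a$. Hence $p\le(a-1)(m-1)$, and so $m+p\le am$.

The resultant of $F$ and $\partial F/\partial y$ with respect to $y$ is a non-zero element of $K[t]$ of degree less than $2am$. If $c$ is not a root of it, then $F|_{t=c}$ is separable of degree $m$, and its irreducible factors correspond to the points of the fiber over $c$. So the number of exceptional values is at most
\[
\tfrac12|\Sigma(L)|+2am\le94am^2+2am\le100am^2.\qedhere
\]
\end{proof}

\begin{corollary}
\label{cor:points}
Let $B$ be a curve of gonality $\gamma$ over $\Bbbk$, and let $C$ be a smooth projective geometrically connected curve of genus $p$ over $\Bbbk(B)$. Let $t$ be a rational function of degree $m\ge2$ on $C$ such that $\Bbbk(t)$ is algebraically closed in the function field of $C$. Then there are at most $200\,\gamma^2m(m+p)$ points $P\in C(\Bbbk(B))$ with $t(P)\in\PP^1(\Bbbk)$.
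\end{corollary}

\begin{proof}
Choose a function $x$ of degree $\gamma$ on $B$ and regard $C$ as a curve over $K$. Its invariants over $K$ are $\gamma m$ and $\gamma p$. By Theorem~\ref{thm:main}, at most $188\gamma^2m(m+p)$ of our points share their fiber with another point. The others are points of total ramification of $t$. By the Hurwitz formula there are at most $2p+2$ of them.
\end{proof}

The following examples show the limits of Corollary~\ref{cor:poly}.

\begin{example}
\label{ex:lower}
Let $F=y-q(t)+x\,s(y)$, where $q$ and $s$ are general polynomials of degrees $a\ge 1$ and $m\ge2$. A value $c$ is exceptional if and only if $s(q(c))=0$, so there are exactly $am$ exceptional values. Thus the linear dependence on $a$ is optimal.
\end{example}

\begin{example}
Let $F=x-t+s(x)y$, where $s$ is a non-zero polynomial. Then $F|_{t=c}$ is divisible by $x-c$ for every root $c$ of $s$. So a uniform bound has to ignore the factors that do not involve $y$.
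\end{example}

\begin{example}[cf.\ \cite{PPV}]
\label{ex:char}
Let $q$ be a power of an odd prime. Over $\overline{\mathbb F}_q$ consider
\[
F=(x+t)y^2-(x^q+t).
\]
Here $a=1$ and $m=2$. The function $(x^q+c)/(x+c)$ has a simple pole if $c\notin\mathbb F_q$, and it equals the square $(x+c)^{q-1}$ if $c\in\mathbb F_q$. Hence there are exactly $q$ exceptional values.
\end{example}

\section{Pencils}
\label{sec:pencils}

Now let $L=K(y)$, so that $C=\PP^1_K$ and $t=A/B$ for coprime polynomials $A,B\in K[y]$. The points of the fiber over $c$ are the distinct irreducible factors of $A-cB$, regarded as a binary form of degree $m$ over $K$. The extension is non-composite exactly when the rational function $A/B\in\Bbbk(x,y)$ is non-composite in the usual sense (see \cite{Bod}).

\begin{theorem}
\label{thm:pencil}
Let $t\in K(y)$ be a non-composite rational function of degree $m\ge1$ in $y$. Then
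\[
|\Sigma(K(y))|\le272\,m\lceil\log_2m\rceil.
\]
\end{theorem}

The improvement over Theorem~\ref{thm:main} comes from the fact that, for points of level at most $H$, relations are defined by only $4u(H)$ linear conditions. Until the proof of the theorem we work in Setup~\ref{setup}. Put $U:=H^0(C,\OOO_C(D_t))$. This space consists of the fractions $f/B$ with $f\in K[y]$ and $\deg f\le m$.

\begin{lemma}
\label{lemma:basis}
There are functions $f_1=1,f_2,\dots,f_m$ with $f_i\in H^0(Y,\OOO_Y(D_t+e_iD_x))$ such that the following holds:
\begin{enumerate}
\item\label{basis:U}
$t,f_1,\dots,f_m$ is a basis of $U$ over $K$;
\item\label{basis:L}
$f_1,\dots,f_{u(h)}$ is a basis of $L_h$ over $K(t)$ for every $h\ge 0$;
\item\label{basis:values}
if $f\in L_h$ is regular on the fiber over $c\in\Bbbk$, then some $K$-linear combination of $f_1,\dots,f_{u(h)}$ has the same values on this fiber as $f$.
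\end{enumerate}
\end{lemma}

\begin{proof}
Put $\UUU:=\pi_*\OOO_Y(D_t)$. Extend the scalars to $\Bbbk(s)$, where $s$ is a new variable. Then $\Gamma$ is identified with the divisor $\{t=s\}$ on $Y_{\Bbbk(s)}$. Since $C=\PP^1_K$, we have $\pi_*\OOO_Y=\OOO$ and $R^1\pi_*\OOO_Y=0$. This gives an exact sequence
\[
0\longrightarrow\OOO\xrightarrow{\ t-s\ }\UUU_{\Bbbk(s)}\longrightarrow\AAA\longrightarrow0.
\]
It splits by \eqref{eq:A}. Hence $\UUU\simeq\OOO^2\oplus\bigoplus_{i\ge2}\OOO(-e_i)$, where $\OOO^2$ is generated by $1$ and $t$. Let $f_2,\dots,f_m$ correspond to the other summands. Then \ref{basis:U} is clear. The summands given by $f_1,\dots,f_m$ map isomorphically onto $\AAA$, which gives \ref{basis:L}.

The ring of functions on the scheme-theoretic fiber over $c$ is $U/K(t-c)$, and $f_1,\dots,f_m$ form a basis of it. Write $f=\sum_{i\le u(h)}g_if_i$ with $g_i\in K(t)$. If some $g_i$ had a pole at $c$, multiplying by a suitable power of $t-c$ would give a linear dependence among the elements of this basis. So all $g_i$ are regular at $c$, and $\sum g_i(c)f_i$ satisfies \ref{basis:values}.
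\end{proof}

\begin{notation}
Choose the coordinate $y$ so that the point $y=\infty$ of $C$ lies neither on $D_t$ nor in $\Sigma(L)$. Then $\deg B=m\ge\deg A$. The space $T:=H^0(C,\Omega^1_Y(2D_t)|_C)$ consists of the forms
\begin{equation}
\label{eq:T}
\alpha=\frac{f\,\dd x+g\,\dd y}{B^2},\qquad f,g\in K[y],\quad\deg f\le2m,\quad\deg g\le2m-2.
\end{equation}
For $P\in\Sigma(L)$, let $q_P\in K[y]$ be its monic minimal polynomial, and put
\[
\langle P,\alpha\rangle:=\Tr_{K(P)/K}\bigl(\alpha|_P/\dd x\bigr)\in K.
\]
For rational forms $\alpha=\alpha_x\dd x+\alpha_y\dd y$ and $\beta=\beta_x\dd x+\beta_y\dd y$, denote by $[\alpha,\beta]$ the differential $(\alpha_x\beta_y-\alpha_y\beta_x)\,\dd y$ on $C$. The symbol $\Res_P$ stands for the residue followed by the trace to $K$. Since $\dd y/\dd x=-\partial_xq_P/\partial_yq_P$ on $P$, we have
\begin{equation}
\label{eq:res}
\langle P,\alpha\rangle=\Res_P\,[\alpha,\dd\log q_P].
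\end{equation}
\end{notation}

\begin{claim}
\label{claim:rank}
The functionals $\langle P,\cdot\,\rangle$ on $T$ with $\lev(P)\le H$ span a space of dimension at most $4u(H)$.
\end{claim}

\begin{proof}
Put $c:=t(P)$. By Lemma~\ref{lemma:basis}\ref{basis:values}, some $K$-linear combination $f_P$ of $f_1,\dots,f_{u(H)}$ equals $1/\nu_P$ at $P$ and vanishes at the other points of the fiber. The form $f_P\,\dd t/(t-c)$ differs from $\dd\log q_P$ by a form regular at $P$, and all its other poles on $C$ lie on $D_t$. By \eqref{eq:res} and the residue theorem,
\[
\langle P,\alpha\rangle=-\sum_{Q\in D_t}\Res_Q\frac{f_P}{t-c}\,[\alpha,\dd t].
\]
The polar divisor of $[\alpha,\dd t]$ is at most $4D_t$, and
\[
\frac{f_P}{t-c}-\sum_{k=1}^4c^{k-1}t^{-k}f_P=\frac{c^4f_P}{t^4(t-c)}
\]
vanishes on $4D_t$. So $\langle P,\cdot\,\rangle$ is a $K$-linear combination of the functionals
\[
\alpha\longmapsto\sum_{Q\in D_t}\Res_Q\,t^{-k}f_i\,[\alpha,\dd t],\qquad1\le k\le4,\quad1\le i\le u(H).\qedhere
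\]
\end{proof}

\begin{claim}
\label{claim:test}
The space $T$ is spanned by finitely many forms $\alpha$ such that $\langle P,\alpha\rangle$ is a polynomial in $x$ of degree at most $2e$ for every $P\in\Sigma(L)$.
\end{claim}

\begin{proof}
Take the forms $vv'\,\dd x$ and $v\,\dd v'-v'\,\dd v$, where $v$ and $v'$ run through $t,f_1,\dots,f_m$. They belong to $T$. The forms of the first kind span the subspace $\{g=0\}$ in \eqref{eq:T}. Modulo this subspace, the expression $v\,\dd v'-v'\,\dd v$ is $K$-bilinear on $U$. Its value on $y^i/B$ and $y^j/B$ is $(j-i)y^{i+j-1}\dd y/B^2$. Hence our forms span $T$.

On the normalization of $\bar P$, the functions $v,v'$ are regular over $\{x\ne\infty\}$, and $\tilde v:=x^{-e}v$, $\tilde v':=x^{-e}v'$ are regular over $\{x\ne0\}$. Moreover,
\[
vv'=x^{2e}\tilde v\tilde v',\qquad v\,\dd v'-v'\,\dd v=x^{2e}(\tilde v\,\dd\tilde v'-\tilde v'\,\dd\tilde v).
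\]
The trace under a finite map of smooth curves takes regular functions and regular $1$-forms to regular ones. So $\langle P,\alpha\rangle$ has no finite poles, and its pole at infinity has order at most $2e$.
\end{proof}

\begin{claim}
\label{claim:kernel}
Let $S\subset\Sigma(L)$ and let $\lambda_P\in\Bbbk[x]$, $P\in S$, be polynomials of degree at most $k$. If $\sum\lambda_P\langle P,\alpha\rangle=0$ for all $\alpha\in T$, then $\lambda\in W_k$.
\end{claim}

\begin{proof}
Put $\eta:=\sum\lambda_P\,\dd\log q_P=\eta_x\dd x+\eta_y\dd y$. As $y\to\infty$ we have $\eta_x=O(y^{-1})$, because the $q_P$ are monic. The condition for $\alpha=\dd x$ reads $\sum\lambda_P\deg q_P=0$, so $\eta_y=O(y^{-2})$. Hence $[\alpha,\eta]$ is regular at $y=\infty$ for all $\alpha\in T$. By \eqref{eq:res} and the residue theorem,
\[
\sum_{Q\in D_t}\Res_Q\frac{(f\eta_y-g\eta_x)\,\dd y}{B^2}=0
\]
for all $f$ and $g$ as in \eqref{eq:T}. The residue pairing on $K[y]/(B^2)$ is perfect, and the orthogonal complement of the polynomials of degree at most $2m-2$ consists of the constants. Therefore
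\[
\eta_y\equiv0,\qquad\eta_x\equiv\mu\pmod{B^2}
\]
for some $\mu\in K$.

Put $\eta':=\eta-\mu\,\dd x$ and consider the differential $[\eta',\dd t]$ on $C$. It is regular at the zeros of $B$ by the above congruences. It is regular at each $P\in S$, because $q_P$ divides $t-t(P)$ there. It is regular at $y=\infty$, because $\partial_xt=O(1)$ and $\partial_yt=O(y^{-2})$. It has no other poles, so it is zero. Thus $\eta'=\psi\,\dd t$ for some $\psi\in L$, and the residues of this form on $C$ are as in Definition~\ref{def:relation}.

It remains to show that $\psi\in L_k$. Fix a closed point $Q\in C$ with $B(Q)=0$. The restriction of $\eta'$ to $Q$ is zero. Taking the trace, we get
\[
\mu\,\dd x=\frac1{[K(Q):K]}\sum_{P\in S}\lambda_P\,\dd\log\Nm_{K(Q)/K}\bigl(q_P(Q)\bigr).
\]
Hence $\eta'=\sum\lambda_P\,\omega_P$, where each $\omega_P$ is a rational multiple of the logarithmic differential of an element of $L^*$. Now Lemma~\ref{lemma:log} applies.
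\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pencil}]
We again use induction on $m$, and we may assume that $m\ge2$. Let $H\ge h_0$ be a real number and let $S$ be the set of points with $H/2<\lev(P)\le H$. The forms from Claim~\ref{claim:test} define a morphism from $\OOO^S$ to a direct sum of copies of $\OOO(2e)$. By Claim~\ref{claim:rank}, its rank $r$ is at most $4u(H)$. Its image has degree at most $2er$, so its kernel is $\bigoplus\OOO(-k_j)$ with $\sum k_j\le2er$. The generator of $\OOO(-k_j)$ is a vector of polynomials of degree at most $k_j$, and it lies in $W_{k_j}$ by Claim~\ref{claim:kernel}. Proposition~\ref{prop:count} with $h=H/2$ and Lemma~\ref{lemma:growth} give
\[
|S|\le8u(H)+64\,e\,u(H)/H<136m.
\]

Apply this to $H=e/2^j$ for all integers $j\ge0$ such that $H\ge h_0$. The intervals $(H/2,H]$ cover $[h_0,e]$. Since $e/h_0<m$, there are at most $\lceil\log_2m\rceil$ of them. So at most $136m\lceil\log_2m\rceil$ points have level at least $h_0$.

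By L\"uroth's theorem, the field $L'$ of Lemma~\ref{lemma:subcover} has the form $K(z)$. By the induction hypothesis, the number of remaining points is at most $272m'\lceil\log_2m'\rceil\le136m\lceil\log_2m\rceil$.
\end{proof}

\begin{remark}
Example~\ref{ex:lower} with $a=1$ shows that Theorem~\ref{thm:pencil} is optimal up to a factor $O(\log m)$. We do not know whether this factor can be removed, or whether $m^2$ can be replaced by $m$ in Corollary~\ref{cor:poly}. The numerical constants have not been optimized.
\end{remark}

\appendix

\section{Products of subspaces}
\label{sec:app}

In this section $\mathbb K$ is any field of characteristic zero, and dimensions are taken over $\mathbb K$. We use the following linear version of Kneser's addition theorem.

\begin{theorem}[\cite{HLX}]
\label{thm:kneser}
Let $L$ be a finite extension of $\mathbb K$, let $V,W\subset L$ be non-zero subspaces, and let $E$ be the subfield $\{f\in L\mid fVW\subset VW\}$. Then
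\[
\dim VW\ge\dim V+\dim W-\dim E.
\]
\end{theorem}

The next statement is a standard consequence.

\begin{corollary}
\label{cor:kneser}
Let $V\subset L$ be a subspace that contains $1$ and generates the field $L$. If $j\ge1$ and $V^j\ne L$, then $\dim V^j\ge\frac{j+1}2\dim V$.
\end{corollary}

\begin{proof}
The case $j=1$ is trivial. Let $j\ge2$ and let $E$ be the stabilizer of $V^j$. Then $E\ne L$, so $V\not\subset E$. Hence $VE$ has dimension at least $2$ over $E$, and
\[
\dim VE-\dim E\ge\tfrac12\dim VE\ge\tfrac12\dim V.
\]
Apply Theorem~\ref{thm:kneser} to $VE$ and $V^{j-1}$, whose product is $V^j$. We get $\dim V^j\ge\dim V^{j-1}+\frac12\dim V$. Since $V^{j-1}\subset V^j\ne L$, the assertion follows by induction.
\end{proof}

\begin{lemma}
\label{lemma:square}
Let $S$ be a finite set and let $W\subset\mathbb K^S$ be a subspace with $\dim W>|S|/2$. Then the span $W^2$ of the coordinatewise products contains a coordinate vector.
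\end{lemma}

\begin{proof}
Otherwise the annihilator of $W^2$ is not contained in any coordinate hyperplane. Since $\mathbb K$ is infinite, it then contains a vector $z$ with no zero coordinates. So $W$ is totally isotropic for the non-degenerate form $\sum z_P\lambda_P\lambda'_P$, and $\dim W\le|S|/2$. This is a contradiction.
\end{proof}

\end{document}
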